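\documentclass[11pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand*\dd{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title[From alignment to Leray solutions]{Alignment with repulsive pair forces: isotropy of the stress and micro-to-macro limits to Leray solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the three-dimensional incompressible Navier--Stokes equations, globally in time and for every initial velocity of finite energy, from a deterministic system of particles with smooth pair forces. The particles repel through a softened inverse-cube potential and align their velocities through a short-range friction. In a regime of widely separated scales, their local mean velocity converges along a subsequence to a Leray solution. The limit is not assumed to be regular, whereas the earlier derivations from deterministic particles known to us stop when the smooth solution does. The dissipation forces monokineticity, which closes the convective term. A space-time $L^2$ bound on the density, independent of the softening length, shows that the repulsion acts in the limit as a scalar pressure.
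\end{abstract}

\maketitle

\section{Introduction}

Given a smooth force $G$ on $[0,\infty)\times\T$, where $\T=\R^3/\mathbb Z^3$, we consider the Navier--Stokes system
\begin{equation}\label{e:macro}
\partial_tu+\dv(u\otimes u)+\nabla p=\nu\Delta u+G,\qquad \dv u=0,\qquad u(0)=u_0.
\end{equation}
{\sc Leray} \cite{Le} showed that finite energy is enough for the existence of a global weak solution. We ask whether such a solution can be obtained, for all times, from deterministic particles that interact in pairs. Our particles obey
\begin{equation}\label{e:micro}
\left\{\begin{aligned}
\dot x_i&=v_i,\\
\dot v_i&=-\frac1{\eps^2N}\sum_{n=1}^N\nabla g(x_i-x_n)+\frac1{h^2N}\sum_{n=1}^N\Psi_h(x_i-x_n)(v_n-v_i)+G(t,x_i),
\end{aligned}\right.
\end{equation}
with $(x_i,v_i)\in\T\times\R^3$. Here $\eps$ is the Mach number and $h$ is the range of the friction.

To define the repulsion, fix a smooth, radial, nonincreasing function $\chi$ supported in $B(0,1/4)$, with $\int\chi=1$ and $\hat\chi\ge0$. The convolution of a radially nonincreasing bump with itself will do. With $\chi_r=r^{-3}\chi(\cdot/r)$, set
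\begin{equation}\label{e:g}
g=\frac1L\int_\ell^1\chi_r\,\frac{\dd r}r,\qquad L=\log\frac1\ell .
\end{equation}
Then $g(x)\approx(4\pi L|x|^3)^{-1}$ for $\ell\ll|x|\ll1$, so $g$ is an inverse-cube potential softened at the length $\ell$.

To define the friction, fix a smooth function $\Psi\not\equiv0$ supported in $B(0,1/4)$, whose values are symmetric nonnegative matrices, with $\Psi(Rz)=R\Psi(z)R^T$ for all $R\in O(3)$. Put $\Psi_h=h^{-3}\Psi(\cdot/h)$. By symmetry,
\begin{equation}\label{e:nu}
\int\Psi=\lambda I,\qquad \frac12\int(\xi\cdot z)^2\Psi(z)\dd z=\nu|\xi|^2I+\nu'\xi\otimes\xi ,
\end{equation}
and this defines the viscosity $\nu>0$ in \eqref{e:macro}. The choice $\Psi=\chi I$ gives the alignment force of {\sc Cucker and Smale} \cite{CS}. The choice $\Psi=\chi\,z\otimes z$ makes all the pair forces central.

We let $h\to0$, with the other parameters depending on $h$ and satisfying
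\begin{equation}\label{e:scaling}
e^{-1/h}\le\eps\le h^{14},\qquad L\ge\exp(h^{-3}).
\end{equation}
Let $\mu^N_t=\frac1N\sum_i\delta_{(x_i(t),v_i(t))}$ be the empirical measure. Its density, momentum and local mean velocity are
\[
\rho^N=\frac1N\sum_i\delta_{x_i},\qquad j^N=\frac1N\sum_iv_i\delta_{x_i},\qquad U^N=(\Psi_h*\rho^N)^{-1}\,\Psi_h*j^N .
\]
Writing $\PP$ for the projection onto divergence-free fields, we can state our main result.

\begin{theo}\label{t:main}
Let $u_0\in L^2(\T)$ be divergence-free. Let $h\to0$ along a sequence, assume \eqref{e:scaling}, and solve \eqref{e:micro} with data that are admissible for $u_0$ in the sense of Definition \ref{d:data}; such data exist for every $u_0$. Then there are a subsequence and a global Leray solution $u$ of \eqref{e:macro} such that, for every $T>0$:
\begin{enumerate}[label=(\roman*)]
\item $\rho^N_t$ converges narrowly to the Lebesgue measure, and for every smooth divergence-free $\varphi$,
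\[
\frac1N\sum_i\varphi(x_i(t))\cdot v_i(t)\longrightarrow\int_\T\varphi\cdot u(t)\dd x .
\]
Both limits are uniform in $t\in[0,T]$.
\item $U^N$ is well defined on $[0,T]\times\T$ for small $h$. In $L^2((0,T)\times\T)$ we have $U^N\rightharpoonup u$ weakly and $\PP U^N\to u$ strongly. Moreover,
\[
\int_0^T\frac1N\sum_i|v_i-U^N(t,x_i)|^2\dd t\le C_Th^2 .
\]
\item At every time $t$ at which the energy inequality \eqref{e:leray} is an equality, $\mu^N_t$ converges narrowly to the monokinetic measure $\delta_{u(t,x)}(v)\otimes\dd x$.
\end{enumerate}
\end{theo}

The theorem requires neither smallness nor smoothness of $u_0$, and it continues through any singularities of $u$. On a time interval where \eqref{e:macro} has a smooth solution, weak--strong uniqueness identifies $u$ with it, so the whole sequence converges there and (iii) applies.

The proof passes through the kinetic counterpart of \eqref{e:micro},
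\begin{equation}\label{e:meso}
\left\{\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+\dv_v(F[f]f)=0,\\
&F[f]=-\eps^{-2}\nabla g*\rho+h^{-2}\big(\Psi_h*j-(\Psi_h*\rho)v\big)+G,
\end{aligned}\right.
\end{equation}
where $\rho=\int f\dd v$ and $j=\int vf\dd v$. For bounded $f$, finite kinetic energy gives $\rho\in L^{5/3}$, which is too weak to control the repulsion near the scale $\ell$. Our second result supplies the missing integrability.

\begin{theo}\label{t:L2}
Assume \eqref{e:scaling} and let $f$ solve \eqref{e:meso} with data as in Definition \ref{d:data}. For every $T>0$ and all small $h$,
\[
\int_0^T\!\!\int_\T\rho^2\dd x\dd t\le C_T\,\eps^{-8/3}\sup_{t\le T}\|f(t)\|_{L^\infty}^{2/3},
\]
where $C_T$ is independent of $h$, $\eps$ and $\ell$.
\end{theo}

\begin{rem}
Theorem \ref{t:main} has three limitations. Dissipation is already present in \eqref{e:micro}, so this is not a derivation from Hamiltonian mechanics. The scales are very far apart: $N$ is at least triply exponential in $1/h$, and the regime is an explicit form of the iterated limit $N\to\infty$, then $\ell\to0$, then $h,\eps\to0$. Finally, the initial velocities must have a small spread around $u_0$, which vanishes in the limit.
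\end{rem}

\subsection{Particle systems and their fluid limits}
Derivations of fluid equations from deterministic particles usually compare the particles with a given smooth solution. {\sc Oelschl\"ager} \cite{O} treated compressible flows in this way. {\sc Brenier} \cite{B}, {\sc Han-Kwan and Iacobelli} \cite{HI} and {\sc Rosenzweig} \cite{R} obtained the incompressible Euler equations, and {\sc Carrillo and Choi} \cite{CC} obtained pressureless systems with alignment. {\sc Deng, Hani and Ma} \cite{DHM} reached the incompressible Navier--Stokes--Fourier system from hard spheres, through the Boltzmann equation and an iterated limit, again for smooth solutions. At the macroscopic level, {\sc Choi and Jung} \cite{CJ} recently passed from the fractional Euler-alignment system with pressure to the fractional Navier--Stokes system, near a constant state.

Leray solutions have been reached from other starting points: from a stochastic lattice gas by {\sc Quastel and Yau} \cite{QY}, and from renormalized solutions of the Boltzmann equation by {\sc Golse and Saint-Raymond} \cite{GS}. We are not aware of an earlier derivation from deterministic pair dynamics. Systems of the form \eqref{e:micro} are also the basis of smoothed particle hydrodynamics \cite{M} and of dissipative particle dynamics \cite{HK}, here without noise.

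\subsection{Monokineticity and the closure of the stress}
With no smooth solution to compare with, each stress in the momentum balance has to be identified by compactness.

For the kinetic stress $\int v\otimes v\,f\dd v$ we use the idea of {\sc Choi, Fabisiak and Peszek} \cite{CFP}, which builds on \cite{FP,JR}. They keep the convective term at the kinetic level, where it is linear, and let the finite dissipation of a strongly singular alignment force make the velocity single-valued. This gives weak solutions of the pressureless $p$-Euler-alignment system as limits of particles. Our weight has size $h^{-5}$ at distances of order $h$, so it acts like the singular weight $|x|^{-5}$. Proposition \ref{p:mono} is a quantitative form of their mechanism, which needs no uniform bound on the speeds.

The repulsion creates a difficulty absent from \cite{CFP}. Its stress is comparable to the potential energy, and energy stored in small-scale fluctuations of the density need not vanish in the limit. If this stress were anisotropic, it would survive as an extra term in \eqref{e:macro}. The anisotropy is governed by $\xi\cdot\nabla\hat g(\xi)$, and for the inverse-cube law this is $O(1/L)$ at all frequencies. The error is therefore at most $L^{-1}\eps^{-2}\|\rho\|_{L^2}^2$, and Theorem \ref{t:L2} makes it vanish. That theorem rests on the compensated integrability of {\sc Serre} \cite{S1}, who also observed that repulsive Vlasov forces lead to positive tensors \cite{S2}. Sound waves may remain, and we remove their contribution by the argument of {\sc Lions and Masmoudi} \cite{LM}.

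Section \ref{sec:pre} contains the definitions and tools. Section \ref{sec:part} compares \eqref{e:micro} with \eqref{e:meso} and gives the energy bounds. In Section \ref{sec:iso} we prove Theorem \ref{t:L2} and the isotropy of the stress. Section \ref{sec:limit} establishes monokineticity and proves Theorem \ref{t:main}. The Appendix verifies the properties of the kernels.

\subsection*{Notation}
Functions supported in $B(0,1/4)$ are identified with their periodizations. Fourier coefficients are $\hat\varphi(k)=\int_\T\varphi e^{-ik\cdot x}\dd x$ for $k\in2\pi\mathbb Z^3$, and $\Pi_K$ is the projection onto $|k|\le K$. The range of $\PP$ includes the constants. For a nonnegative matrix $A$ we write $|v|_A^2=v\cdot Av$. The $1$-Wasserstein distance is $W_1$. Integrals without a domain are taken over all variables except time.

We work on an arbitrary interval $[0,T]$, with $h$ small depending on $T$. Constants in $\lesssim$ and $O(\cdot)$ may depend on $T$, $\chi$, $\Psi$, $G$, the bound on the initial energy and a fixed test function. They never depend on $h,\eps,\ell,N$ or $t$.

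\section{Preliminaries}\label{sec:pre}

\subsection{Weak formulation and initial data}

\begin{definition}[\textbf{Leray solution}]\label{d:leray}
A divergence-free field $u\in L^2_{loc}([0,\infty);H^1(\T))$, weakly continuous in time with values in $L^2(\T)$, is a Leray solution of \eqref{e:macro} if for all $t\ge0$ and all smooth divergence-free $\varphi$,
\begin{gather}
\int\varphi\cdot u(t)-\int\varphi\cdot u_0=\int_0^t\!\!\int\big(\nabla\varphi:u\otimes u+\nu u\cdot\Delta\varphi+G\cdot\varphi\big),\label{e:weak}\\
\frac12\|u(t)\|_{L^2}^2+\nu\int_0^t\|\nabla u\|_{L^2}^2\le\frac12\|u_0\|_{L^2}^2+\int_0^t\!\!\int G\cdot u.\label{e:leray}
\end{gather}
\end{definition}

\begin{definition}[\textbf{Admissible data}]\label{d:data}
Initial data for \eqref{e:micro}, indexed by $h$, are admissible for $u_0$ if there are smooth densities $f_0=f_0^h$ on $\T\times\R^3$ such that:
\begin{enumerate}[label=(\roman*)]
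\item $0\le f_0\le e^{1/h}$, $\int f_0\dd v\equiv1$, and $\int|v-u_0(x)|^2f_0\to0$ as $h\to0$;
\item $f_0$ and $\mu_0^N$ are supported in $\{|v|\le1/h\}$;
\item $W_1(\mu^N_0,f_0)\le\exp(-\ell^{-7})$.
\end{enumerate}
\end{definition}

\begin{rem}
Admissible data exist for every $u_0$. Put $u_0^h=\chi_{\sqrt h}*u_0$, so that $|u_0^h|\lesssim h^{-3/4}$, and take $f_0=\chi_h(v-u_0^h(x))$. If the particles are drawn independently from $f_0$, then (iii) holds with probability tending to one as $N\to\infty$, by the law of large numbers.
\end{rem}

\subsection{Compensated integrability and the kernels}
We use the following result of Serre \cite[Section 2]{S1}. The divergence of a matrix field is taken row by row.

\begin{theo}\label{t:serre}
If $A\in C^1_c(\R^n;\R^{n\times n})$ is symmetric and nonnegative, then
\[
\int_{\R^n}(\det A)^{\frac1{n-1}}\le c_n\Big(\int_{\R^n}|\Dv A|\Big)^{\frac n{n-1}}.
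\]
\end{theo}

The next lemma is proved in the Appendix.

\begin{lem}\label{l:kernel}
The kernels have the following properties.
\begin{enumerate}[label=(\alph*)]
\item $g$ is radial and nonincreasing, $|\nabla^mg|\lesssim\ell^{-3-m}$ for $m\le2$, and $-z\cdot\nabla g\le3g+\chi/L$.
\item $0\le\hat g\le1=\hat g(0)$ and $|\nabla\hat g(\xi)|\lesssim L^{-1}(1+|\xi|)^{-1}$. In particular, $1-\hat g(\xi)\lesssim L^{-1}\log(2+|\xi|)$.
\item $\lambda,\nu>0$, and $M(\xi):=\int(1-\cos\xi\cdot z)\Psi(z)\dd z\ge c\min\{1,|\xi|^2\}I$ for some $c>0$.
\end{enumerate}
\end{lem}

\section{The particle system and its kinetic counterpart}\label{sec:part}

The forces in \eqref{e:micro} are smooth and grow linearly in the velocities. Hence \eqref{e:micro} has a unique global solution, and $\mu^N$ solves \eqref{e:meso} in the sense of distributions. By the standard fixed point argument of Dobrushin \cite{D}, together with the bound on the speeds below, \eqref{e:meso} also has a unique global smooth solution $f$ starting from $f_0$.

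\begin{prop}[Stability]\label{p:stab}
For $t\le T$, both $\mu^N_t$ and $f(t)$ are supported in $\{|v|\le\ell^{-5}\}$, and $W_1(\mu^N_t,f(t))\le e^{-1/\ell}$.
\end{prop}

\begin{proof}
For either solution, the largest speed $R(t)$ on the support satisfies
\[
R(t)\le h^{-1}+C\int_0^t\big(\eps^{-2}\ell^{-4}+h^{-5}R(s)\big)\dd s .
\]
Thus $R\lesssim\eps^{-2}\ell^{-4}e^{Ch^{-5}T}$, and $R\le\ell^{-5}$ by \eqref{e:scaling}. On this range of velocities the pair force has Lipschitz constant $O(\eps^{-2}\ell^{-5}+h^{-6}\ell^{-5})$, which is at most $\ell^{-6}$.

Transport an optimal coupling of $\mu^N_0$ and $f_0$ by the two characteristic flows, and let $w(t)$ be the mean distance between coupled points. Then $w(t)\le w(0)+C\ell^{-6}\int_0^tw$. Hence $W_1(\mu^N_t,f(t))\le w(t)\le\exp(CT\ell^{-6}-\ell^{-7})\le e^{-1/\ell}$.
\end{proof}

From now until the last step of the proof of Theorem \ref{t:main} we work with $f$. Define $a$, $b$ and the dissipation $D$ by
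\[
a=\frac{\rho-1}\eps,\qquad \hat b(k)=\sqrt{\hat g(k)}\,\hat a(k),\qquad
D=\frac1{h^2}\iint|v-w|^2_{\Psi_h(x-y)}f(x,v)f(y,w).
\]
Since $\hat a(0)=0$, we have
\begin{equation}\label{e:pot}
\int\rho\,g*\rho=1+\eps^2\|b\|_{L^2}^2.
\end{equation}

\begin{prop}[Energy equality]\label{p:energy}
For all $t\ge0$,
\begin{equation}\label{e:energy}
\frac12\int|v|^2f(t)+\frac12\|b(t)\|_{L^2}^2+\frac12\int_0^tD=\frac12\int|v|^2f_0+\int_0^t\!\!\int G\cdot j .
\end{equation}
In particular, $\int|v|^2f$, $\|j\|_{L^1}$, $\|b\|_{L^2}$ and $\int_0^TD$ are $O(1)$ on $[0,T]$.
\end{prop}

\begin{proof}
Test \eqref{e:meso} with $|v|^2/2$. Exchanging $(x,v)$ and $(y,w)$ shows that the friction contributes $-D/2$. The repulsion contributes $-\eps^{-2}\int j\cdot\nabla g*\rho$, which equals $-\frac12\frac{\dd}{\dd t}\|b\|_{L^2}^2$ by \eqref{e:pot} and the continuity equation. Also $b(0)=0$. The bounds follow from $\|j\|_{L^1}^2\le\int|v|^2f$ and Gronwall's lemma.
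\end{proof}

The stiff repulsion keeps the density uniform on scales of order $h$ and larger.

\begin{lem}\label{l:density}
For $t\le T$ and every $\Phi\in C^2(\T)$,
\begin{equation}\label{e:unif}
\Big|\int\Phi\,(\rho-1)\Big|\lesssim\eps\|\Phi\|_{C^2}.
\end{equation}
Consequently,
\begin{equation}\label{e:cons}
\|\Psi_h*\rho-\lambda I\|_{C^2}\lesssim h^7,\qquad \|f(t)\|_{L^\infty}\le\exp(Ch^{-2}).
\end{equation}
Moreover, for every fixed smooth field $\varphi$ and uniformly in $x$,
\begin{equation}\label{e:visc}
\cL\varphi(x):=\frac1{h^2}\int\Psi_h(x-y)\big(\varphi(y)-\varphi(x)\big)\rho(y)\dd y=\nu\Delta\varphi+\nu'\nabla\dv\varphi+O(h^2).
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{l:kernel}(b), $\hat g(k)\ge1/2$ for $|k|\le L$. For the other modes we use $|\hat\rho(k)|\le1$. This gives
\[
\|\rho-1\|_{H^{-2}}^2\lesssim\eps^2\|b\|_{L^2}^2+\sum_{|k|>L}|k|^{-4}\lesssim\eps^2+L^{-1}\lesssim\eps^2,
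\]
which implies \eqref{e:unif}.

Since $\|\Psi_h\|_{C^4}\lesssim h^{-7}$, the first bound in \eqref{e:cons} follows. Along characteristics, $f$ grows at the rate $-\dv_vF[f]=h^{-2}\tr(\Psi_h*\rho)\lesssim h^{-2}$, and this proves the second bound.

By \eqref{e:unif}, replacing $\rho$ by $1$ in $\cL\varphi$ costs $O(\eps h^{-7})$. Taylor's formula, the evenness of $\Psi$ and \eqref{e:nu} then give \eqref{e:visc}.
\end{proof}

\section{Isotropy of the repulsive stress}\label{sec:iso}

\begin{proof}[Proof of Theorem \ref{t:L2}]
$\diamond$ {\sc Step 1.} {\it A positive tensor.} Introduce the Irving--Kirkwood stress \cite{IK},
\[
S(x)=-\frac1{2\eps^2}\int_{\R^3}\!\int_0^1z\otimes\nabla g(z)\,\rho\big(x+(1-s)z\big)\rho(x-sz)\dd s\dd z .
\]
It is symmetric and nonnegative, because $g$ is radial and nonincreasing. For a smooth field $\varphi$, the oddness of $\nabla g$ gives
\[
\frac1{\eps^2}\int\rho\,\varphi\cdot\nabla g*\rho=\frac1{2\eps^2}\iint\nabla g(z)\cdot\big(\varphi(y+z)-\varphi(y)\big)\rho(y+z)\rho(y)\dd z\dd y=-\int S:\nabla\varphi .
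\]
Thus $\Dv S=\eps^{-2}\rho\,\nabla g*\rho$. By Lemma \ref{l:kernel}(a) and \eqref{e:pot},
\[
\int\tr S\le\frac1{2\eps^2}\Big(3\int\rho\,g*\rho+\frac{\|\chi\|_{L^\infty}}L\Big)\lesssim\eps^{-2}.
\]
Consider the symmetric nonnegative $4\times4$ tensor
\[
A(t,x)=\int(1,v)\otimes(1,v)f\dd v+\begin{pmatrix}0&0\\0&S\end{pmatrix}.
\]
The balance laws for mass and momentum read
\[
\Dv_{t,x}A=\Big(0,\ h^{-2}\big(\rho\,\Psi_h*j-(\Psi_h*\rho)j\big)+\rho G\Big).
\]
The right-hand side is $O(h^{-5})$ in $L^1(\T)$. Hence, uniformly in $t\le T$,
\[
\|A(t)\|_{L^1(\T)}+\|\Dv_{t,x}A(t)\|_{L^1(\T)}\lesssim\eps^{-2}.
\]

Extend $A$ periodically in $x$. Fix $\zeta\in C_c^\infty(\R^3;[0,1])$ equal to $1$ on $[0,1]^3$, and let $\theta\in C_c^\infty((0,T);[0,1])$ satisfy $\int|\theta'|\le2$. Apply Theorem \ref{t:serre} with $n=4$ to $\theta(t)\zeta(x)A$, and let $\theta$ increase to $1$. We obtain
\begin{equation}\label{e:det}
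\int_0^T\!\!\int_\T(\det A)^{1/3}\lesssim\eps^{-8/3}.
\end{equation}

\smallskip
$\diamond$ {\sc Step 2.} {\it A lower bound on the determinant.} Fix $(t,x)$ with $\rho>0$, and put
\[
B=\sup_{s\le T}\|f(s)\|_{L^\infty},\qquad \bar v=j/\rho,\qquad P=\int(v-\bar v)\otimes(v-\bar v)f\dd v .
\]
The matrix $P$ is positive definite. The determinant is monotone on nonnegative matrices, so dropping $S$ and taking a Schur complement gives $\det A\ge\rho\det P$.

We have $\int|v-\bar v|^2_{P^{-1}}f\dd v=3$. By Chebyshev's inequality, the ellipsoid $\{|v-\bar v|_{P^{-1}}^2\le6/\rho\}$ carries mass at least $\rho/2$. Its volume is $C\rho^{-3/2}(\det P)^{1/2}$. Therefore $\det P\gtrsim\rho^5B^{-2}$ and
\[
(\det A)^{1/3}\gtrsim\rho^2B^{-2/3}.
\]
Together with \eqref{e:det}, this proves the theorem.
\end{proof}

\begin{rem}
In dimension $d$ the same computation controls $\rho^{1+3/d}$. Dimension three is the largest in which this reaches the exponent $2$ needed below.
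\end{rem}

The following commutator estimate is of the kind used in modulated energy arguments \cite{Sy}. What matters here is that the leading term involves only $\dv\varphi$ and that the remainder carries the factor $1/L$.

\begin{prop}\label{p:iso}
For every fixed smooth field $\varphi$,
\[
-\frac1{\eps^2}\int\rho\,\varphi\cdot\nabla g*\rho=\int\Big(\frac{g*a}\eps+\frac{b^2}2\Big)\dv\varphi+O\big(L^{-1}\|a\|_{L^2}^2\big),
\]
and $L^{-1}\int_0^T\|a\|_{L^2}^2\dd t\to0$ as $h\to0$.
\end{prop}

\begin{proof}
Write $\rho=1+\eps a$. The term linear in $a$ equals $\eps^{-1}\int(g*a)\dv\varphi$. In the quadratic term, symmetrization under $k\mapsto-k-m$ gives
\[
\int a\,\varphi\cdot\nabla g*a=\frac i2\sum_{k,m}\hat\varphi(m)\cdot\big[k\hat g(k)-(k+m)\hat g(k+m)\big]\hat a(k)\hat a(-k-m).
\]
The bracket equals $-m\sqrt{\hat g(k)\hat g(k+m)}+r(k,m)$, where
\[
r(k,m)=k\big(\hat g(k)-\hat g(k+m)\big)+m\Big(\sqrt{\hat g(k)\hat g(k+m)}-\hat g(k+m)\Big).
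\]
The first part of the bracket contributes exactly $-\frac12\int b^2\dv\varphi$. Since $|\sqrt{st}-t|\le|s-t|$ for $s,t\ge0$, Lemma \ref{l:kernel}(b) yields
\[
|r(k,m)|\le(|k|+|m|)\,|\hat g(k)-\hat g(k+m)|\lesssim\frac{|m|}L\,\frac{|k|+|m|}{1+(|k|-|m|)_+}\lesssim\frac{(1+|m|)^2}L .
\]
By the Cauchy--Schwarz inequality in $k$, the contribution of $r$ is at most $CL^{-1}\|a\|_{L^2}^2\sum_m(1+|m|)^2|\hat\varphi(m)|$. This proves the identity.

Finally, $\|a\|_{L^2}^2\le\eps^{-2}\int\rho^2$. By Theorem \ref{t:L2}, \eqref{e:cons} and \eqref{e:scaling},
\[
L^{-1}\int_0^T\|a\|_{L^2}^2\dd t\lesssim\eps^{-14/3}\exp\big(Ch^{-2}-h^{-3}\big)\longrightarrow0.\qedhere
\]
\end{proof}

\section{Micro- to macroscopic limit}\label{sec:limit}

\subsection{Monokineticity}
By \eqref{e:cons} we may define $U=(\Psi_h*\rho)^{-1}\Psi_h*j$. Since $\|j\|_{L^1}\lesssim1$,
\begin{equation}\label{e:crude}
|\nabla^mU|\lesssim h^{-3-m},\qquad m=0,1,2.
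\end{equation}

\begin{prop}\label{p:mono}
For $t\le T$,
\begin{gather}
\int|v-U(x)|^2f\lesssim h^2D\lesssim1,\qquad \|U\|_{L^2}\lesssim1,\label{e:mono}\\
\sum_k\min\{|k|^2,h^{-2}\}\,|\hat U(k)|^2\lesssim1+D.\label{e:high}
\end{gather}
Moreover, for every fixed smooth function $\Phi$,
\begin{equation}\label{e:closure}
\Big|\int\Phi\,(j-U)\dd x\Big|+\Big|\int\Phi\,v\otimes v\,f-\int\Phi\,U\otimes U\dd x\Big|\lesssim h\big(1+\sqrt D\big).
\end{equation}
\end{prop}

\begin{proof}
The definition of $U$ says that $\int\Psi_h(x-y)(w-U(x))f(y,w)\dd y\dd w=0$. Expanding the square around $U(x)$, we find for all $(x,v)$ that
\[
\int|v-w|^2_{\Psi_h(x-y)}f(y,w)\dd y\dd w\ge|v-U(x)|^2_{\Psi_h*\rho(x)} .
\]
Integration against $f(x,v)$ gives
\begin{equation}\label{e:var}
\int|v-U|^2_{\Psi_h*\rho}\,f\le h^2D\le4\int|v|^2_{\Psi_h*\rho}\,f .
\end{equation}
With \eqref{e:cons}, this proves the first part of \eqref{e:mono}, and hence $\int|U|^2\rho\lesssim1$. By \eqref{e:unif} and \eqref{e:crude}, replacing $\rho$ by $1$ in the integral of $|U|^2$, $\Phi U$ or $\Phi\,U\otimes U$ costs $O(\eps h^{-8})$. This gives $\|U\|_{L^2}\lesssim1$. It also gives \eqref{e:closure}, by the Cauchy--Schwarz inequality and the bound $|v\otimes v-U\otimes U|\le|v-U|(|v|+|U|)$.

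To prove \eqref{e:high}, put $H(x,y)=h^{-2}|U(x)-U(y)|^2_{\Psi_h(x-y)}$. Write
\[
U(x)-U(y)=(U(x)-v)+(v-w)+(w-U(y))
\]
and use \eqref{e:var} to get $\iint H\rho(x)\rho(y)\le9D$. By \eqref{e:crude}, $\|H\|_{C^2}\lesssim h^{-13}$. Applying \eqref{e:unif} in each variable, we obtain
\[
\iint H\dd x\dd y\le9D+C\eps h^{-13}\le9D+Ch.
\]
By Plancherel's theorem the left-hand side equals $2h^{-2}\sum_k\overline{\hat U(k)}\cdot M(hk)\hat U(k)$, and Lemma \ref{l:kernel}(c) completes the proof.
\end{proof}

We can now close the momentum balance. Test \eqref{e:meso} with $\varphi(x)\cdot v$. After exchanging the two particles, the friction contributes $\int j\cdot\cL\varphi$. Lemma \ref{l:density} and Propositions \ref{p:iso} and \ref{p:mono} then show that, for every fixed smooth $\varphi$,
\begin{equation}\label{e:mom}
\begin{split}
\frac{\dd}{\dd t}\int\varphi\cdot j={}&\int\Big(\nabla\varphi:U\otimes U+U\cdot(\nu\Delta\varphi+\nu'\nabla\dv\varphi)+G\cdot\varphi\Big)\\
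&+\int\Big(\frac{g*a}\eps+\frac{b^2}2\Big)\dv\varphi+e_\varphi(t),\qquad \|e_\varphi\|_{L^1(0,T)}\to0 .
\end{split}
\end{equation}

\subsection{Convergence to a Leray solution}

\begin{proof}[Proof of Theorem \ref{t:main}]
$\diamond$ {\sc Step 1.} {\it The divergence-free part.} If $\dv\varphi=0$, then \eqref{e:mom} and \eqref{e:mono} show that $t\mapsto\int\varphi\cdot j(t)-\int_0^te_\varphi$ is uniformly bounded and uniformly Lipschitz. Apply the Arzel\`a--Ascoli theorem to each Fourier mode, and extract a diagonal subsequence over the modes and over $T\in\mathbb N$. Along it, $\widehat{\PP j}(t,k)$ converges locally uniformly in $t$ to a continuous function $\hat u(t,k)$, for every $k$.

By \eqref{e:closure} and \eqref{e:mono}, these are the coefficients of a divergence-free field $u\in L^\infty(0,T;L^2)$. It is weakly continuous in time because its coefficients are continuous. Definition \ref{d:data}(i) gives $u(0)=u_0$. Since $|\hat j(t,k)|\lesssim1$,
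\begin{equation}\label{e:conv}
\int\varphi\cdot j(t)\to\int\varphi\cdot u(t)\quad\text{uniformly on }[0,T]
\end{equation}
for every smooth divergence-free $\varphi$. By \eqref{e:high} and Fatou's lemma, $u\in L^2(0,T;H^1)$, and for $1\le K\le1/h$,
\begin{equation}\label{e:tail}
\|U-\Pi_KU\|_{L^2((0,T)\times\T)}+\|u-\Pi_Ku\|_{L^2((0,T)\times\T)}\lesssim K^{-1},
\end{equation}
with a constant independent of $K$.

\smallskip
$\diamond$ {\sc Step 2.} {\it Sound waves.} Fix $K$ and set $\alpha=\Pi_Ka$ and $q=\Pi_K(I-\PP)j$. Both take values in fixed finite-dimensional spaces. Both are bounded uniformly in $h$ and $t$, in the case of $\alpha$ because $\hat g\ge1/2$ on these modes. The continuity equation, and \eqref{e:mom} multiplied by $\eps$ and applied to gradient fields, give
\begin{equation}\label{e:wave}
\eps\partial_t\alpha+\dv q=0,\qquad \eps\partial_tq+\nabla\alpha=\mathcal R,\qquad \mathcal R\to0\ \text{ in }L^1(0,T;L^\infty).
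\end{equation}
Here we also used that $\hat g(k)\to1$ for each fixed $k$.

The first equation says that $q=-\eps\partial_t\nabla\Delta^{-1}\alpha$. Hence $q\rightharpoonup0$ in $L^2((0,T)\times\T)$. Since $q$ is a gradient, \eqref{e:wave} also yields
\[
\Dv(q\otimes q)=\tfrac12\nabla|q|^2+q\dv q=\tfrac12\nabla\big(|q|^2-\alpha^2\big)-\eps\partial_t(\alpha q)+\alpha\mathcal R .
\]
Therefore, for divergence-free $\varphi$ and $t\le T$,
\begin{equation}\label{e:qq}
\int_0^t\!\!\int\nabla\varphi:q\otimes q\longrightarrow0 .
\end{equation}

\smallskip
$\diamond$ {\sc Step 3.} {\it The equation.} By \eqref{e:closure} and Step 1,
\[
\Pi_KU-\Pi_Ku-q\to0\quad\text{in }L^2((0,T)\times\T).
\]
Together with \eqref{e:tail}, this gives $U\rightharpoonup u$ and $\PP U\to u$ in that space. In the product $\Pi_KU\otimes\Pi_KU$ the mixed terms tend to zero weakly, because $q\rightharpoonup0$. The term $q\otimes q$ is handled by \eqref{e:qq}. Using \eqref{e:tail} once more, we find for divergence-free $\varphi$ that
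\[
\limsup_{h\to0}\Big|\int_0^t\!\!\int\nabla\varphi:(U\otimes U-u\otimes u)\Big|\lesssim K^{-1}.
\]
As $K$ is arbitrary, we may pass to the limit in the time integral of \eqref{e:mom}. This gives \eqref{e:weak}.

\smallskip
$\diamond$ {\sc Step 4.} {\it The energy inequality.} Fix $K$ and take $\varphi=\Pi_Ku(t)$. These fields are divergence-free and range over a bounded subset of a finite-dimensional space, so the limits below are uniform in $t\le T$. From $|v-\varphi|^2\ge0$, \eqref{e:conv} and \eqref{e:unif},
\[
\int|v|^2f(t)\ge2\int\varphi\cdot j-\int|\varphi|^2\rho\longrightarrow\|\varphi\|_{L^2}^2 .
\]
Similarly, expand $|(v-w)-(\varphi(x)-\varphi(y))|^2_{\Psi_h(x-y)}\ge0$, integrate against $h^{-2}f(x,v)f(y,w)$, and use \eqref{e:visc}. This gives
\[
D(t)\ge-4\int j\cdot\cL\varphi+2\int\rho\,\varphi\cdot\cL\varphi\longrightarrow2\nu\|\nabla\varphi\|_{L^2}^2 .
\]
Letting $K\to\infty$, we conclude that for every $t$,
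\begin{equation}\label{e:lsc}
\liminf_{h\to0}\int|v|^2f(t)\ge\|u(t)\|_{L^2}^2,\qquad\liminf_{h\to0}\int_0^tD\ge2\nu\int_0^t\|\nabla u\|_{L^2}^2 .
\end{equation}
By Definition \ref{d:data}(i), \eqref{e:closure} and Step 3, the right-hand side of \eqref{e:energy} converges to that of \eqref{e:leray}. Thus \eqref{e:leray} holds, and $u$ is a Leray solution.

Suppose now that \eqref{e:leray} is an equality at time $t$. Then \eqref{e:energy} and \eqref{e:lsc} give $\int|v|^2f(t)\to\|u(t)\|_{L^2}^2$, and so
\[
\lim_{h\to0}\int|v-\Pi_Ku(t,x)|^2f(t)=\|u(t)-\Pi_Ku(t)\|_{L^2}^2 .
\]
Recall that $\rho(t)\to1$ narrowly by \eqref{e:unif}. For a bounded Lipschitz function $\Phi(x,v)$ it follows that
\[
\limsup_{h\to0}\Big|\int\Phi f(t)-\int\Phi(x,u(t,x))\dd x\Big|\le2\,\mathrm{Lip}(\Phi)\,\|u(t)-\Pi_Ku(t)\|_{L^2}.
\]
Letting $K\to\infty$ shows that $f(t)\to\delta_{u(t,x)}(v)\otimes\dd x$ narrowly.

\smallskip
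$\diamond$ {\sc Step 5.} {\it Return to the particles.} On $\{|v|\le\ell^{-5}\}$, the functions
\[
\varphi(x)\cdot v,\qquad \Psi_h(y-x),\qquad \Psi_h(y-x)v,\qquad |v-U(t,x)|^2
\]
have Lipschitz constants at most $\ell^{-6}$ in $(x,v)$, uniformly in $y$ and $t$. By Proposition \ref{p:stab}, their integrals against $\mu^N_t$ and against $f(t)$ differ by $O(\ell^{-6}e^{-1/\ell})$. In particular, $\Psi_h*\rho^N$ is invertible by \eqref{e:cons}, and $\|U^N-U\|_{L^\infty}\lesssim h^{-3}\ell^{-6}e^{-1/\ell}\le h$.

Assertion (i) now follows from \eqref{e:unif} and \eqref{e:conv}. Assertion (ii) follows from Step 3, \eqref{e:mono} and the bound on $\int_0^TD$. Assertion (iii) follows from Step 4 and Proposition \ref{p:stab}.
\end{proof}

\appendix
\section{Proof of Lemma \ref{l:kernel}}

(a) Each $\chi_r$ is radial and nonincreasing, and $|\nabla^m\chi_r|\lesssim r^{-3-m}$. These properties pass to the average \eqref{e:g}. Integrating the identity $-z\cdot\nabla\chi_r=3\chi_r+r\partial_r\chi_r$ against $\dd r/(Lr)$ gives
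\[
-z\cdot\nabla g=3g+\frac{\chi-\chi_\ell}L\le3g+\frac\chi L .
\]

(b) We have $\hat g(\xi)=L^{-1}\int_\ell^1\hat\chi(r\xi)\dd r/r$ and $0\le\hat\chi\le1=\hat\chi(0)$. Furthermore,
\[
\xi\cdot\nabla\hat g(\xi)=\frac1L\int_\ell^1\partial_r\big[\hat\chi(r\xi)\big]\dd r=\frac{\hat\chi(\xi)-\hat\chi(\ell\xi)}L=O\Big(\frac{\min\{1,|\xi|\}}L\Big).
\]
Since $\hat g$ is radial, this is the stated bound on $\nabla\hat g$. Integrating it along a ray gives the bound on $1-\hat g$.

(c) We have $3\lambda=\int\tr\Psi>0$. For a unit vector $e$, the continuous nonnegative function $e\cdot\Psi(z)e$ has integral $\lambda$, so it is positive on an open set. Hence, for $\xi\ne0$, both $M(\xi)$ and $\int(\xi\cdot z)^2\Psi\dd z$ are positive definite. Taking $e\perp\xi$ in \eqref{e:nu} gives $\nu>0$. Finally, $M(\xi)=\frac12\int(\xi\cdot z)^2\Psi\dd z+O(|\xi|^4)$ near the origin, and $M(\xi)\to\lambda I$ as $|\xi|\to\infty$. The lower bound follows by continuity and compactness. \qed

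\end{document}
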